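\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{Repulsion of fronts and soliton resolution for the generalized Benjamin, Bona and Mahony equation with a large power}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $(1-\partial_x^2)\partial_tu+\partial_x(\epsilon u+|u|^p)=0$ for $p$ larger than an absolute constant. For $\epsilon=0$, the generalized equal width equation, we prove soliton resolution for all data in the energy space and in continuous time: every solution splits into solitons, which carry all of its energy, and a remainder which tends to zero uniformly on the line. For $\epsilon=1$, the generalized Benjamin--Bona--Mahony equation, every large solution resolves into finitely many solitons outside a cone of relatively slow speeds. These solitons carry all but an arbitrarily small fraction of the natural energy scale of the data.

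We use neither integrability nor closeness of the data to solitons. The key is a rigidity theorem for the leading edge of a solution. It rests on an approximate first integral, inherited from Liouville's equation, which shows that whatever follows the leading crest raises it.
\end{abstract}

\section{Introduction}

This paper concerns the long time behaviour of the solutions on $\R$ of
\begin{equation}\label{eq}
(1-\partial_x^2)\partial_tu+\partial_x(\epsilon u+f(u))=0,\qquad f(u)=|u|^p .
\end{equation}
For $\epsilon=1$ this is the generalized Benjamin--Bona--Mahony (gBBM) equation \cite{BBM}. For $\epsilon=0$ it is the generalized equal width (GEW) equation, see \cite{MMC}. The substitution
\begin{equation}\label{scaling}
u\mapsto\lambda^{-1}u(\lambda^{1-p}t,x)
\end{equation}
turns $\epsilon$ into $\lambda^{1-p}\epsilon$, so GEW is the scale invariant equation behind the large solutions of gBBM. Equation \eqref{eq} is an ordinary differential equation in $H^1(\R)$. Its solutions are global and conserve $\|u\|_{H^1}$ and
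\[
E(u)=\int_\R\Big(\frac\epsilon2u^2+F(u)\Big)dx,\qquad F(u)=\frac{|u|^pu}{p+1}.
\]
For $c\ne0$ with $\epsilon/c<1$ it has the solitons $Q_c(x-ct)$, where
\[
Q_c(x)=\operatorname{sgn}(c)\Big(\frac{p+1}2|c|k^2\Big)^{\frac1{p-1}}\sech^{\frac2{p-1}}\Big(\frac{p-1}2kx\Big),\qquad k=\sqrt{1-\epsilon/c}.
\]

Solutions which start near a soliton are well understood. For $p=2$, asymptotic stability is due to Miller and Weinstein \cite{MW}, El Dika \cite{ElD}, Mizumachi \cite{Miz04} and Martel \cite{Martel}. Cuccagna, Del Santo and Maeda \cite{CDM} recently proved it for all $p>1$ and all orbitally stable solitons of gBBM with $c>1$. Well separated sums of solitons are treated by El Dika and Martel \cite{ElDM}.

Behind these results lies the expectation, supported by computations such as \cite{BMR}, that \emph{every} solution resolves into solitons and a decaying remainder. For equations of KdV type, the published large data theorems known to us depend on complete integrability; see Eckhaus and Schuur \cite{ES} for KdV and Gassot, G\'erard and Miller \cite{GGM} for Benjamin--Ono. No such structure is available for \eqref{eq}, and already for $p=2$ collisions are inelastic \cite{MMC,MMM}. Among non-integrable models, soliton resolution is known for radial energy critical waves \cite{DKM,JL}, by quite different methods.

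We prove soliton resolution for \eqref{eq} when $p$ is large. A \emph{train} for the datum $u_0$ is an at most countable, possibly empty, family of speeds $c_j\neq0$ and $C^1$ curves $y_j$ such that, as $t\to+\infty$,
\[
\dot y_j(t)\to c_j,\qquad |y_i(t)-y_j(t)|\to\infty\ \ (i\ne j),\qquad\text{and}\qquad\sum_j\|Q_{c_j}\|_{H^1}^2\le\|u_0\|_{H^1}^2 .
\]

\begin{theorem}[Soliton resolution for GEW]\label{thm:gew}
There is $p_0$ such that for $p\ge p_0$ and $\epsilon=0$ every $u_0\in H^1(\R)$ has a train with the following properties. The finite sums $S_\sigma(t)=\sum_{|c_j|>\sigma}Q_{c_j}(\cdot-y_j(t))$ satisfy
\begin{align}
&\lim_{t\to+\infty}\|u(t)-S_\sigma(t)\|_{H^1(|x|\ge2\sigma t)}=0\quad\text{for every }\sigma>0,\label{gew1}\\
&\lim_{\sigma\to0}\ \limsup_{t\to+\infty}\|u(t)-S_\sigma(t)\|_{L^\infty(\R)}=0.\label{gew2}
\end{align}
Moreover $E(u_0)=\sum_jE(Q_{c_j})$.
\end{theorem}

\begin{theorem}[Large solutions of gBBM]\label{thm:bbm}
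Let $p\ge p_0$, $\epsilon=1$ and $\delta>0$. There is $\Lambda$ such that every $u_0$ with $\lambda:=\|u_0\|_{H^1}\ge\Lambda$ has a finite train whose sum $S(t)=\sum_jQ_{c_j}(\cdot-y_j(t))$ satisfies
\[
\lim_{t\to+\infty}\|u(t)-S(t)\|_{H^1(|x|\ge\delta\lambda^{p-1}t)}=0,\qquad\Big|E(u_0)-\sum_jE(Q_{c_j})\Big|\le\delta\lambda^{p+1}.
\]
Moreover $\|u(t)-S(t)\|_{L^\infty(\R)}\le\delta\lambda$ outside a set of times of upper density at most $\delta$.
\end{theorem}

Here $\lambda$, $\lambda^{p-1}$ and $\lambda^{p+1}$ are the natural scales of amplitude, speed and energy. In particular, large multiples of any profile $\phi$ with $\int|\phi|^p\phi\ne0$ emit solitons. Both theorems allow equal speeds $c_i=c_j$.

A \emph{front} is a nonzero solution of GEW in $C^1(\R,H^1)$ such that, for some $C,\sigma>0$,
\begin{equation}\label{front}
|u(t,x)|\le Ce^{-\frac34(x-\sigma t)}\quad\text{for }t\le0 .
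\end{equation}
No decay is prescribed on the left. The core of the paper is the following result, proved in \S\ref{sec:front}.

\begin{theorem}[Rigidity of fronts]\label{thm:front}
Let $p\ge p_0$. For every front there are $0<c_-\le c_+$ and functions $x_\pm(t)$ such that
\[
\big\|e^{\frac34x}\big(u(t,\cdot+x_\pm(t))-Q_{c_\pm}\big)\big\|_{H^1}\to0\quad\text{as }t\to\pm\infty .
\]
If $c_-=c_+$, then $u$ is a soliton.
\end{theorem}

Large exponents help for the following reason. Near a crest of height $H$ put $u=H(1+U/p)$ and $\xi=px$. After a change of time, GEW formally becomes Liouville's equation $U_{\xi\tau}=e^U$, which has the classical first integral $U_{\xi\xi}-\frac12U_\xi^2$. Its counterpart for GEW is
\[
\mathcal N=\frac{u^2-u_x^2}{u}-\frac2{p+1}(u-u_{xx}),
\]
which vanishes on all solitons. We show that $\mathcal N$ solves a linear system which, near the leading crest, is a contraction driven by the rest of the solution. Since $f\ge0$, this forcing can only raise the crest. The height of the crest is bounded, so the forcing is integrable.

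The rest of the argument builds on known ideas. The combination of virial estimates, compactness and a rigidity theorem comes from Martel and Merle \cite{MM}; Molinet \cite{Mol} has a rigidity theorem of this kind for positive momentum solutions of Camassa--Holm. The weighted spaces are those of Pego and Weinstein \cite{PW}. The splitting into a small solution and a weighted part is due to Mizumachi \cite{Miz09}. The multiplier in Lemma \ref{lem:lin} is adapted from Martel \cite{Martel}.

Several questions are left open. We do not compute $p_0$, and small exponents such as $p=2$ are out of reach of the method. So is $f(u)=|u|^{p-1}u$, since we use $f\ge0$. For gBBM we do not describe the solution inside the slow cone beyond the bounds in Theorem \ref{thm:bbm}.

\section{Notation}

\begin{enumerate}
\item We write $g(u)=\epsilon u+f(u)$ and $G(u)=\frac\epsilon2u^2+F(u)$. We assume $p\ge5$ and, after scaling, $|\epsilon|\le1$.
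\item We set $R_+h(x)=\int_x^\infty e^{x-x'}h(x')dx'$ and $R_-h(x)=\int_{-\infty}^xe^{x'-x}h(x')dx'$. Then $R:=(1-\partial_x^2)^{-1}=\frac12(R_++R_-)$ and $\partial_xR=\frac12(R_+-R_-)$. The operator $\partial_xR$ is bounded from $L^2$ to $H^1$, also with weights $e^{\theta x}$ or $e^{\theta|x|}$, $|\theta|<1$.
\item We fix $a=3/4$. The spaces $L^2_a$ and $H^1_a$ have norms $\|e^{ax}v\|_{L^2}$ and $\|v\|_a:=\|e^{ax}v\|_{H^1}$. The inner product of $H^1$ is $(u,v)$, and
\[
\|v\|^2_{{\rm loc},y}:=\int e^{-|x-y|/4}(v^2+v_x^2)\,dx .
\]
\item Solutions of \eqref{eq} satisfy $\partial_tu=-\partial_xRg(u)$ and
\begin{equation}\label{flux}
\partial_tG(u)+\tfrac12\partial_x\big(R_+g(u)\,R_-g(u)\big)=0 .
\end{equation}
\item Solutions with a given $H^1$ bound are uniformly continuous in $(t,x)$. So for $\theta>0$ there is $\mu(\theta)>0$ such that $\Phi:=R_+f(u)\,R_-f(u)\ge0$ satisfies
\begin{equation}\label{pos}
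|u(t,x)|\ge\theta\ \Longrightarrow\ \int_{x-1}^{x+1}\Phi(t,x')dx'\ge\mu(\theta),\quad\int_t^{t+1}\Phi(t',x)dt'\ge2\mu(\theta).
\end{equation}
\end{enumerate}

\section{Linearization and modulation}

Fix $c^\sharp>0$ and let $Q^\sharp$ be the soliton of GEW with speed $c^\sharp$. Put $\mathcal L=c^\sharp\partial_x-\partial_xRf'(Q^\sharp)$.

\begin{lemma}\label{lem:lin}
In $H^1_a$, zero is an isolated eigenvalue of $\mathcal L$, with generalized kernel spanned by $Q_c'$ and $\partial_cQ_c$ at $c=c^\sharp$. If $\Pi$ is the corresponding spectral projection, then $\|e^{t\mathcal L}(1-\Pi)\|\le Ce^{-t/C}$ for $t\ge0$.
\end{lemma}

\begin{proof}
By scaling take $c^\sharp=1$. Write $Q=Q^\sharp$, $\beta=f'(Q)$ and $L_1=1-\partial_x^2-\beta$, so that $\mathcal L=\partial_xRL_1$. In $H^1_a$ the group $e^{t\partial_x}$ has norm $e^{-at}$ and $\partial_xR\beta$ is compact. Hence $e^{t\mathcal L}$ is quasi-compact. By \cite[\S V.3]{EN}, the spectrum in $\Re\lambda\ge0$ consists of finitely many eigenvalues of finite multiplicity, and $e^{t\mathcal L}$ decays exponentially on the complementary spectral subspace. It remains to find these eigenvalues.

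If $\mathcal Lu=0$, then $L_1u=0$, so $u$ is a multiple of $Q'$. We have $L_1\partial_cQ=-(1-\partial_x^2)Q$, so $\mathcal L\partial_cQ=-Q'$. The Jordan chain ends here, because $(\mathcal Lu,Q)=0$ for all $u$ while $(\partial_cQ,Q)>0$.

Let $\mathcal Lu=\lambda u$ with $\lambda\ne0$ and $\Re\lambda\ge0$. Then
\[
u(x)=-\int_x^\infty e^{\lambda(x-x')}(R\beta u)'(x')\,dx',\qquad R\beta u,\ (R\beta u)'=O(e^{-|x|}).
\]
If $\Re\lambda>0$, then $u\in H^2$, $\int\bar uL_1u=0$ and $(u,Q)=0$. By Sturm's theorem $L_1$ has one negative eigenvalue. The function $u$ is $L_1$-orthogonal to the negative direction $\partial_cQ$, so $L_1u=0$ and $u=0$.

Let $\lambda=i\tau$. As $x\to-\infty$, $u$ and two derivatives agree with $\alpha e^{i\tau x}$ up to $O(e^{-|x|})$, for some $\alpha$. Put $\psi=L_1u$ and $v=R\psi=u-R\beta u$. Then
\begin{equation}\label{dual}
v'=i\tau u,\qquad\psi'=i\tau\psi+\beta v' .
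\end{equation}
The function $|v|^2-|v'|^2+2\tau\Im(u'\bar u)$ has zero derivative and vanishes at $+\infty$. Its limit at $-\infty$ is $(1+\tau^2)|\alpha|^2$, so $\alpha=0$. Now \eqref{dual} gives $\psi,\psi'=O(e^{-p|x|})$.

Write $\psi=\gamma q$ with $\gamma=Q^p$, and let $R'$ be the kernel of $\partial_xR$. Since $R\gamma=Q$ and $\gamma'=\beta Q'$, \eqref{dual} becomes
\[
\gamma q'+\beta\int R'(x-x')\gamma(x')\big(q(x)-q(x')\big)dx'=i\tau\gamma q .
\]
Multiply by $Q'\bar q$, integrate and take the real part. Use
\[
2\Re\big[\bar q(x)(q(x)-q(x'))\big]=|q(x)-q(x')|^2+|q(x)|^2-|q(x')|^2 .
\]
The last two terms contribute $\frac12\int(\gamma Q')'|q|^2$, which cancels $\Re\int\gamma Q'q'\bar q$. After symmetrization we are left with
\[
\iint_{x>x'}e^{x'-x}\gamma(x)\gamma(x')\Big[\frac{\gamma'}\gamma(x')-\frac{\gamma'}\gamma(x)\Big]|q(x)-q(x')|^2\,dx\,dx'=0 .
\]
Since $\log\gamma$ is strictly concave, $q$ is constant. Then $\tau q=0$, so $\psi=0$ and $u=0$.
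\end{proof}

The solitons depend smoothly on $(c,\epsilon)$. By the implicit function theorem, if $|\epsilon|$ is small and $\tilde u(\cdot+x_0)$ is close to $Q^\sharp$ in $H^1_a$, there is a unique $(c,y)$ near $(c^\sharp,x_0)$, depending in a $C^1$ way on $\tilde u$, such that
\begin{equation}\label{mod}
\tilde u(\cdot+y)=Q_c+v,\qquad\Pi v=0 .
\end{equation}

\section{Main estimates}

We remove solitons one at a time. This produces forcing terms, which the following class accommodates. Let $C_1$ be a large absolute constant, $\sigma>0$ and $|\epsilon|\le\sigma/C_1$.

A function $u\in C^1([T_0,\infty),H^1)$ is \emph{$\sigma$-admissible} if $\limsup_{t\to\infty}\|u\|_{H^1}\le1$ and
\begin{equation}\label{forced}
\partial_tu=-\partial_xRg(u)+\sum_{i=1}^J\mathcal F_i,\qquad J\ge0,
\end{equation}
where the $\mathcal F_i$ are continuous in $H^1$ and have the following property. For each $i$ there are a $C^1$ curve $y_i$, such that $\dot y_i$ has a finite limit larger than $\sigma$, and a continuous function $\kappa_i(t)\in[\frac14,\frac23]$, such that
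\[
\rho_i(t):=\big\|e^{\kappa_i|x-y_i|}\mathcal F_i\big\|_{H^1}^2+\int e^{-2\kappa_i|x-y_i|}|u|^pdx\quad\text{is integrable in }t .
\]
For such $u$ we define a threshold, the position of the leading edge and its speed:
\[
h_0=\Big(\frac\sigma{C_1p}\Big)^{\frac1{p-1}},\qquad z(t)=\sup\{x:|u(t,x)|\ge h_0\},\qquad V(u)=\limsup_{t\to\infty}\frac{z(t)}t .
\]

We say that $u$ \emph{emits a soliton} if there are $C^1$ functions $c(t)$, $y(t)$ with the following properties.
\begin{itemize}
\item Both $c$ and $\dot y$ tend to some $c_\infty>\sigma$, and $|y-y_i|\to\infty$ for all $i$.
\item The remainder $r=u-Q_{c(t)}(\cdot-y(t))$ is $\sigma$-admissible, with curves $y_1,\dots,y_J,y$.
\item $\limsup\|r\|_{H^1}^2=\limsup\|u\|_{H^1}^2-\|Q_{c_\infty}\|_{H^1}^2$.
\end{itemize}

\begin{lemma}[Virial inequality]\label{lem:split}
Let $u$ be $\sigma$-admissible and $0<\delta\le h_0$. For all large $T$ there is a solution $w$ of \eqref{forced} on $[T,\infty)$, with the same $\mathcal F_i$, such that $\tilde u:=u-w\in C^1([T,\infty),H^1_a)$ and the following hold.
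\begin{enumerate}
\item[(a)] $\|u\|_{H^1}\le2$ and $\|w\|_{H^1}\le\delta$ on $[T,\infty)$, and $\sum_i\int_T^\infty\rho_i\le\delta^2$.
\item[(b)] If $\dot y\ge\sigma_1\ge\frac12C_1(|\epsilon|+\delta^{p-1})$ on an interval $I\subset[T,\infty)$, then $\sigma_1\int_I\|w\|^2_{{\rm loc},y(t)}dt\le C\delta^2$.
\item[(c)] If $\sigma'\ge\sigma$ and $z(t)\le\zeta+\sigma't$ on $[T,T']$, then $Z(t)=e^{-a(\zeta+\sigma't)}\|\tilde u(t)\|_a$ satisfies $Z(t)\le C(p,\sigma)+e^{-\sigma(t-T)/2}Z(T)$ on $[T,T']$.
\end{enumerate}
\end{lemma}

We call $u=\tilde u+w$ a \emph{$\delta$-splitting}. Since $\delta$ is arbitrary, (a) and (c) give
\begin{equation}\label{slow}
V(u)\le\sigma\ \Longrightarrow\ \|u(t)\|_{H^1(x\ge\sigma't)}\to0\quad\text{for every }\sigma'>\sigma .
\end{equation}

\begin{proposition}[Continuation]\label{prop:cont}
Given $c^\sharp>0$, there are $C$ and an arbitrarily small $\delta_0>0$ with the following property. Let $u$ be $\sigma$-admissible, with $V(u)>\sigma$, and let $u=\tilde u+w$ be a $\delta$-splitting with $|\epsilon|\le\delta\le\min\{\delta_0/C,h_0/2\}$. Suppose that $\|\tilde u(t_0,\cdot+x_0)-Q^\sharp\|_a\le\delta$ for some $t_0\ge T$ and $x_0$. Define $c,y,v$ by \eqref{mod} up to the first time $t_1\le\infty$ at which $\|v\|_a+|c-c^\sharp|=\delta_0$. Then $t_1-t_0\ge C^{-1}\log(\delta_0/\delta)-C$, and on $[t_0,t_1)$ we have $|\dot c|+|\dot y-c^\sharp|\le c^\sharp/2$ and
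\begin{equation}\label{J}
\mathcal J:=\big(u,Q_c(\cdot-y)\big)-\tfrac12\|Q_c\|_{H^1}^2\ge\tfrac12\|Q^\sharp\|_{H^1}^2-C\delta .
\end{equation}
If $t_1=\infty$, then $u$ emits a soliton.
\end{proposition}

\begin{proposition}[Emission]\label{prop:emit}
Let $p\ge p_0$ and $\sigma>0$. There is $\epsilon_0>0$ such that, for $|\epsilon|\le\epsilon_0$, every $\sigma$-admissible $u$ with $V(u)>\sigma$ emits a soliton.
\end{proposition}

These three results are proved in \S\ref{sec:virial}--\ref{sec:emit}.

\begin{proof}[Proof of Theorems \ref{thm:gew} and \ref{thm:bbm}]
By \eqref{scaling} we may assume $\|u_0\|_{H^1}=1$. In Theorem \ref{thm:bbm} this makes $\epsilon=\lambda^{1-p}$ as small as we like.

\emph{Extraction.} Fix $\sigma$ and let $|\epsilon|\le\epsilon_0$. The solution is $\sigma$-admissible with $J=0$. Apply Proposition \ref{prop:emit} to it and to the successive remainders. Each step lowers the limiting squared norm by a fixed amount, so after finitely many steps $V\le\sigma$ and \eqref{slow} applies. Do the same for $-u(t,-x)$, which solves \eqref{eq} with $-\epsilon$. We obtain a finite train with $|c_j|>\sigma$ whose sum satisfies
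\begin{equation}\label{outer}
\|u(t)-S(t)\|_{H^1(|x|\ge\sigma't)}\to0\quad\text{for every }\sigma'>\sigma .
\end{equation}
Since the solitons separate, $E(u_0)=\sum E(Q_{c_j})+E(u-S)+o(1)$.

\emph{The slow region.} Multiply \eqref{flux} by the function $x$ truncated at $\pm3\sigma T$ and integrate. Since $R_\pm g(u)=R_\pm f(u)+O(\epsilon)$ in $L^2$,
\[
\int_0^T\int_{|x|\le3\sigma T}\Phi\,dx\,dt\le C(\sigma+|\epsilon|)T .
\]
By \eqref{pos}, the times at which $\|u(t)\|_{L^\infty(|x|\le2\sigma t)}>\theta$ have upper density at most $C\sigma/\mu(\theta)$. Solitons with $|c_j|\le2\sigma$ have height $O(\sigma^{1/(p-1)})$. So, given $\theta>0$, for all small $\sigma$
\begin{equation}\label{good}
\|u(t)-S(t)\|_{L^\infty}\le2\theta\quad\text{outside a set of times of upper density at most }\theta .
\end{equation}
At such good times $|E(u-S)|\le C(|\epsilon|+\theta^{p-1})$. This proves Theorem \ref{thm:bbm}.

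\emph{The case $\epsilon=0$.} We can continue the extraction along a sequence of thresholds tending to zero, and we obtain a single train. Only finitely many of its speeds exceed a given $\sigma$ in modulus. Hence \eqref{outer} and \eqref{good} hold with $S=S_\sigma$. This gives \eqref{gew1} and the energy identity.

To prove \eqref{gew2}, fix $\theta_0>0$, then a small $\theta$, then a small $\sigma$. For large $t$ there are good times $t'\in[t/2,t]$ and $t''\in[t+1,2t]$. Let $|x_0|\le2\sigma t$. At both times
\[
\int_{x_0}^\infty F(u)\,dx=\sum_{c_j>5\sigma}E(Q_{c_j})+O(\theta^{p-1}+\sigma)+o(1),
\]
because $\sum_{|c_j|\le5\sigma}\int|F(Q_{c_j})|\le C\sigma\sum_j\|Q_{c_j}\|_{H^1}^2$. By \eqref{flux} the left side is nondecreasing in time. By \eqref{pos} it gains at least $\mu(\theta_0)$ between $t$ and $t+1$ if $|u(t,x_0)|\ge\theta_0$. This is impossible for small $\theta$ and $\sigma$. So $|u|<\theta_0$ on $|x|\le2\sigma t$ for all large $t$, and \eqref{gew2} follows.
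\end{proof}

\section{The virial inequality: proof of Lemma \ref{lem:split}}\label{sec:virial}

Let $w(T)=\chi u(T)$, where $\chi$ is a smooth cutoff equal to $1$ near $+\infty$. By taking $T$ large and moving $\chi$ to the right, we can make $\mu^2:=\|w(T)\|_{H^1}^2+\sum_i\int_T^\infty\rho_i$ as small as we like. We also have $\dot y_i\ge\sigma$ for $t\ge T$. The function $w$ satisfies
\begin{equation}\label{local}
\partial_t\frac{w^2+w_x^2}2+\partial_x\big(w\,Rg(w)-G(w)\big)=\sum_i(w\mathcal F_i+w_x\partial_x\mathcal F_i).
\end{equation}
Let $\phi(x)=\frac18\int_{-\infty}^xe^{-|x'|/4}dx'$. As long as $\|w\|_{H^1}\le\delta$, a curve as in (b) gives
\begin{equation}\label{vir}
\frac d{dt}\int\phi(x-y)\frac{w^2+w_x^2}2dx+\frac{\sigma_1}{32}\|w\|_{{\rm loc},y}^2\le C\sum_i\rho_i^{1/2}\|w\|_{{\rm loc},y_i}.
\end{equation}
Take $y=y_i$, sum over $i$ and integrate. We get $\sum_i\int\|w\|_{{\rm loc},y_i}^2dt\le C(J,\sigma)\mu^2$. Integrating \eqref{local} without a weight then gives $\|w\|_{H^1}^2\le C(J,\sigma)\mu^2$. For small $\mu$ this proves (a) by continuity, and \eqref{vir} gives (b).

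The difference satisfies
\begin{equation}\label{tilde}
\partial_t\tilde u=-\partial_xR\big(g(u)-g(w)\big),\qquad|g(u)-g(w)|\le\big(|\epsilon|+p\max\{|u|,|w|\}^{p-1}\big)|\tilde u| .
\end{equation}
We regard this as a linear equation with a bounded coefficient. Since $\tilde u(T)$ vanishes near $+\infty$, we get $\tilde u\in C^1([T,\infty),H^1_a)$. In the situation of (c), the coefficient is at most $2\sigma/C_1$ on $x\ge\zeta+\sigma't$, while $g(u)-g(w)$ is bounded elsewhere. So $\dot Z\le-\frac\sigma2Z+C(p)$. \qed

\section{Bounding the modulated remainder: proof of Proposition \ref{prop:cont}}

In this section constants depend on $p$ and $c^\sharp$. We work in the variable $\xi=x-y(t)$ and write
\[
Q=Q_{c(t)},\qquad r=u-Q=v+w,\qquad W=\|w\|_{{\rm loc},y}.
\]
For small $\delta_0$ the decay rate $k$ of $Q$ lies in $[0.95,1.05]$. All our functions are bounded and $f$ is uniformly convex, so
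\[
N:=f(Q+r)-f(Q)-f'(Q)r\quad\text{satisfies}\quad C^{-1}|r|^p\le N\le Cr^2 .
\]
We put $\eta=\int_{-\infty}^{-1}e^{k\xi}N\,d\xi\ge0$.

\emph{Step 1: the weighted estimate.} Let $\mathcal H=f(u)-f(w)-f(Q)-f'(Q)v$. Then
\[
|\mathcal H|\le C(|v|+|w|)|v|+CQ|w|\qquad\text{and}\qquad|\mathcal H|\le N+C|w| .
\]
The first bound gives $\|\mathcal H\|_{L^2_a}\le C(\|v\|_a+W)$. Let $B\ge1$. Use the first bound for $\xi\ge-B$ and the second for $\xi\le-B$. Since $2a-k\ge\frac14$,
\begin{equation}\label{H}
\|\mathcal H\|_{L^2_a}^2\le Ce^{2aB}\delta_0^2\|v\|_a^2+CW^2+Ce^{-B/4}\eta .
\end{equation}
By \eqref{tilde},
\[
\partial_tv=\frac{\dot y}{c^\sharp}\mathcal Lv+(\dot y-c)Q'-\dot c\,\partial_cQ+\partial_\xi R\Big[\Big(\frac{\dot y}{c^\sharp}f'(Q^\sharp)-f'(Q)-\epsilon\Big)v-\mathcal H\Big].
\]
Applying $\Pi$ gives
\begin{equation}\label{modest}
|\dot y-c|+|\dot c|\le C\big(\delta_0\|v\|_a+\|\mathcal H\|_{L^2_a}\big)\le C\delta_0 .
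\end{equation}
Lemma \ref{lem:lin}, after the change of time $dt\mapsto(\dot y/c^\sharp)dt$, gives
\begin{equation}\label{duh}
\|v(t)\|_a\le C\delta e^{-(t-t_0)/C}+C\int_{t_0}^te^{-(t-t')/C}\big(\delta_0\|v\|_a+\|\mathcal H\|_{L^2_a}\big)dt' .
\end{equation}
Gronwall's inequality yields the lower bound for $t_1-t_0$. Now use Young's inequality, \eqref{H} and Lemma \ref{lem:split}(b). If $\delta_0$ is small in terms of $B$,
\begin{equation}\label{L2}
\int_{t_0}^t\big(\|v\|_a^2+\|\mathcal H\|_{L^2_a}^2+W^2\big)dt'\le C\delta^2+Ce^{-B/4}\int_{t_0}^t\eta\,dt' .
\end{equation}

\emph{Step 2: repulsion.} Since $c(1-\partial_\xi^2)Q'=g'(Q)Q'$, a direct computation gives
\[
\dot{\mathcal J}=\int NQ'\,d\xi+(c-\dot y)(r,Q')+\dot c\,(r,\partial_cQ)+\sum_i(\mathcal F_i,Q).
\]
For $\xi\le-1$, $Q'$ is comparable to $e^{k\xi}$. The remaining part of the first integral is $O(\|v\|_a^2+W^2)$. Moreover $|u|\ge1/C$ for $|\xi|\le1$, so
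\begin{equation}\label{sep}
e^{-2\kappa_i|y-y_i|}\le C\rho_i,\qquad|(\mathcal F_i,Q)|\le C\rho_i^{1/2}e^{-\kappa_i|y-y_i|}\le C\rho_i .
\end{equation}
With \eqref{modest} we obtain
\[
C^{-1}\eta-C\Theta\le\dot{\mathcal J}\le C\eta+C\Theta,\qquad\Theta:=\|v\|_a^2+\|\mathcal H\|_{L^2_a}^2+W^2+\sum_i\rho_i .
\]
Fix $B$ large. Then \eqref{L2} gives
\[
\mathcal J(t)\ge\mathcal J(t_0)+C^{-1}\int_{t_0}^t\eta\,dt'-C\delta^2,
\]
which proves \eqref{J}.

\emph{Step 3: the case $t_1=\infty$.} Since $\mathcal J$ is bounded, $\eta$ and $\Theta$ are integrable, and $\mathcal J$ converges. By \eqref{duh}, $\|v\|_a\to0$. By \eqref{local}, $\frac d{dt}W^2$ is integrable, so $W\to0$. Thus $\mathcal J=\frac12\|Q_c\|_{H^1}^2+o(1)$. As $\partial_c\|Q_c\|_{H^1}^2>0$ near $(c,\epsilon)=(c^\sharp,0)$, $c$ has a limit $c_\infty$. By \eqref{modest}, $\dot y\to c_\infty$.

Since $|w|\le h_0/2$, we have $z(t)\le y(t)+O(1)$, so $c_\infty\ge V(u)>\sigma$. The norm identity follows from $(r,Q)\to0$. By \eqref{sep}, $e^{-2|y-y_i|}$ is integrable. It is also Lipschitz, so $|y-y_i|\to\infty$.

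The remainder $r$ solves \eqref{forced} with the additional term
\[
\mathcal F_{J+1}=-\partial_\xi R\big[f(Q+r)-f(Q)-f(r)\big]+(\dot y-c)Q'-\dot c\,\partial_cQ .
\]
The bracket is $O(Q^{p-1}|r|+Q|r|^{p-1})$, and $\int e^{-k|\xi|}|r|^p\le C(\eta+\Theta)$. With $y_{J+1}=y$ and $\kappa_{J+1}=k/2$ we get $\rho_{J+1}\le C(\eta+\Theta)$. For $i\le J$, \eqref{sep} shows that replacing $u$ by $r$ multiplies $\rho_i$ by at most a constant. So $r$ is $\sigma$-admissible. \qed

\section{Emission of solitons: proof of Proposition \ref{prop:emit}}\label{sec:emit}

We assume Theorem \ref{thm:front} and argue by contradiction. Let $\epsilon_n\to0$, and let $u_n$ be $\sigma$-admissible, with $V(u_n)>\sigma$, and emit no soliton.

\begin{lemma}\label{lem:comp}
Let $u_n=\tilde u_n+w_n$ be $\delta_n$-splittings with $\delta_n\to0$. Suppose that, after translations in $t$ and $x$, they are defined on $[-T_n,\infty)$ with $T_n\to\infty$, and that $\|\tilde u_n(t)\|_a\le Ce^{a\sigma_1t}$ on $[-T_n,0]$ for some $\sigma_1>0$. Then, along a subsequence, $\tilde u_n(t)\to U(t)$ in $H^1_a$ for all $t$, where $U$ is zero or a front.
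\end{lemma}

\begin{proof}
By \eqref{tilde}, $\tilde u_n$ and $\partial_t\tilde u_n$ are bounded in $H^1$, and $\|\tilde u_n\|_a$ is bounded on compact time intervals. So a subsequence converges locally uniformly to some $U$ satisfying \eqref{front}. By dominated convergence $f(\tilde u_n)\to f(U)$ in $L^2_a$. Also
\[
g(u_n)-g(w_n)-f(\tilde u_n)=O\big((|\epsilon_n|+\delta_n)|\tilde u_n|\big).
\]
Hence $U$ solves GEW and $\tilde u_n(t)-\tilde u_n(t')\to U(t)-U(t')$ in $H^1_a$. Finally, $\|\tilde u_n(t')\|_a$ and $\|U(t')\|_a$ are $O(e^{a\sigma_1t'})$, and we let $t'\to-\infty$.
\end{proof}

Let $\mathcal S$ be the set of $c>0$ with the following property. Along a subsequence there are $\delta_n$-splittings with $\delta_n\to0$, times $t_n$ in their domains and points $x_n$ such that $\tilde u_n(t_n,\cdot+x_n)$ converges in $H^1_a$ to the GEW soliton of speed $c$. If a front arises as in Lemma \ref{lem:comp}, then its speed $c_+$ belongs to $\mathcal S$.

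\emph{The set $\mathcal S$ is not empty.} Take $\delta_n$-splittings with $\delta_n\to0$. For each $n$, the function $z(t)-\sigma t$ is upper semicontinuous and unbounded above. So there are arbitrarily large times at which it takes a record value $\zeta$, with $\zeta$ arbitrarily large. Choose such a time $t_n\ge T+n$ with $Z(T)\le1$ in Lemma \ref{lem:split}(c), and translate $(t_n,z(t_n))$ to the origin. Lemma \ref{lem:comp} applies with $\sigma_1=\sigma$. Since $|U(0,0)|=h_0$, the limit is a front.

The set $\mathcal S$ is bounded because $\|u_n\|_{H^1}\le2$. By a diagonal argument it contains its supremum $c^\sharp$. Apply Proposition \ref{prop:cont} to the corresponding sequence, with $\delta\to0$. Since no soliton is emitted, the exit times $t_1$ are finite, and $t_1-t_0\to\infty$. Translate $(t_1,y(t_1))$ to the origin. Lemma \ref{lem:comp} applies with $\sigma_1=c^\sharp/2$, and we may assume that the functions $c$ and $y$ converge locally uniformly.

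The limit $U$ is a front. For $t\le0$ it satisfies \eqref{mod} with
\begin{equation}\label{exit}
\|v\|_a+|c-c^\sharp|\le\delta_0,\quad\text{with equality at }t=0,
\end{equation}
and it satisfies \eqref{J} with $\delta=0$.

Let $t\to-\infty$. The $H^1_a$ norms of $U(t,\cdot+y)$ and $U(t,\cdot+x_-)$ are bounded above and below, so $y-x_-$ is bounded. Theorem \ref{thm:front} and the Cauchy--Schwarz inequality give $\limsup\mathcal J\le\frac12\|Q_{c_-}\|_{H^1}^2$. By \eqref{J}, $c_-\ge c^\sharp$.

On the other hand $c_+\in\mathcal S$, so $c_+\le c^\sharp$. By Theorem \ref{thm:front}, $U$ is a soliton of speed $c^\sharp$. Uniqueness in \eqref{mod} then gives $v=0$ and $c=c^\sharp$ at $t=0$, contradicting \eqref{exit}. \qed

\section{Proof of Theorem \ref{thm:front}}\label{sec:front}

Let $u$ be a front. We write $f=f(u)$, $F=F(u)$ and
\[
P_\pm=R_\pm f,\qquad X=u+u_x,\qquad Y=u-u_x,\qquad m=u-u_{xx},\qquad\Gamma(t,x)=\int_{-\infty}^tf\,dt' .
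\]
By \eqref{front}, $u=\frac12(R_-\Gamma-R_+\Gamma)$. Hence $u_x=\Gamma-R\Gamma$, $u$ is $C^2$ in $x$, and
\[
m=-\Gamma_x,\qquad X=\Gamma-R_+\Gamma .
\]
By \eqref{front} and Gronwall's inequality in $H^1_a$, $\Gamma$ and $\Gamma_x$ are $O(e^{-px/2})$ as $x\to+\infty$, locally uniformly in $t$.

\subsection{A new time variable}

In this subsection constants may depend on $u$. Define $y(t)$ and $s$ by
\[
2e^{y}=\int e^x\,\Gamma\,dx,\qquad s=x-y(t).
\]
Since $\Gamma\ge0$,
\begin{equation}\label{env}
|u|\le e^{-s},\qquad u=e^{-s}-\int_x^\infty\cosh(x'-x)\Gamma\,dx',\qquad\int e^sf\,dx=2\dot y .
\end{equation}
In particular $0<\dot y\le C$, and $e^su\to1$ as $s\to+\infty$. By \eqref{front}, $y\le\sigma t+C$ for $t\le0$.

Let $\mathbf e(t,x)=\int_x^\infty F\,dx'$. By \eqref{flux} it is nondecreasing in $t$, and it tends to $0$ as $t\to-\infty$. Define $b$, a substitute for the logarithm of the height of the front, by
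\[
e^{(p-1)b}=\sup_xe^{2s}\mathbf e(t,x).
\]
By \eqref{env}, $e^{2s}\mathbf e\le\frac1{p+1}\int e^{2s}|u|^{p+1}$ is at most $\int|u|^{p-1}$ and at most $2\dot y/(p+1)$. Thus
\begin{equation}\label{b}
b\le C,\qquad e^{(p-1)b}\le\frac{2\dot y}{p+1},\qquad b+\frac{2y}{p-1}\ \text{is nondecreasing}.
\end{equation}
It follows that $\dot y\ge C^{-1}e^{-2y}$ for $t\ge0$, so $y$ maps $\R$ onto $\R$. From now on $y$ is the time variable, $\partial_y$ is taken at fixed $x$, and a hat denotes division by $\dot y$. We have
\begin{equation}\label{hat}
\int e^s\hat f\,ds=2,\qquad\hat P_\pm\le2e^{-s},\qquad\hat f\le e^{-s}e^{-(p-1)(s+b)} .
\end{equation}
The scaling \eqref{scaling} subtracts $\log\lambda$ from both $y$ and $b$. To keep track of the past we set
\[
\tilde b(y)=\inf_{y'\le y}\Big[b(y')+\frac{y-y'}2\Big]\le b(y).
\]
By \eqref{b},
\begin{equation}\label{tb}
\tilde b(y+1)\ge\min\Big\{\tilde b(y)+\frac12,\ b(y)-\frac2{p-1}\Big\}.
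\end{equation}

\begin{lemma}\label{lem:finite}
The function $\tilde b$ is finite and $\limsup_{y\to-\infty}\tilde b(y)>-\infty$.
\end{lemma}

\begin{proof}
Since $y(t)-\sigma t/2\to-\infty$ as $t\to-\infty$, there are arbitrarily negative $t_1$ with $y(t_1)-y(t)\ge\frac\sigma2(t_1-t)$ for all $t\le t_1$. Put $y_1=y(t_1)$. For large $d$, let $y(t)=y_1-d$ and $y(t')=y_1-2d$. Then $t-t'\le4d/\sigma$, so $\dot y\ge\sigma/8$ at some time in $[t',t-1]$. At that time, \eqref{env} and the boundedness of $u$ give a point $x$ with $|s|\le C$ and $|u|\ge1/C$. By \eqref{flux} and \eqref{pos}, $\mathbf e(t,x)\ge1/C$. Since $x\ge y_1-2d-C$,
\[
b(y_1-d)\ge-C-\frac{2d}{p-1}.
\]
By \eqref{b} this extends to all $d\ge0$. So $\tilde b(y_1)\ge-C$, with $C$ independent of $t_1$.
\end{proof}

\subsection{The approximate first integral}

Put $n=\frac{p+1}2$. Where $u>0$ we define
\[
\nu=\frac{u_x}u,\qquad\mathcal N=\frac{XY}u-\frac mn,\qquad W_-=XP_--2F,\qquad W_+=YP_+-2F .
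\]
The functions $\mathcal N$ and $W_\pm$ vanish for positive solitons. We have
\begin{gather*}
X_t=f-P_+,\qquad Y_t=P_--f,\qquad m_t=-f_x,\\
X_x=X-m,\qquad Y_x=m-Y,\qquad\partial_xP_\pm=\pm(P_\pm-f).
\end{gather*}
These give $\partial_xW_+=mP_+-fX$ and $\partial_xW_-=fY-mP_-$, and then
\begin{align}
&\nu_x=-(n-1)(1-\nu^2)+n\,\mathcal N/u,\label{ric}\\
&\mathcal N_t=\frac{X^2P_--Y^2P_+}{2u^2}-\frac{\nu f}n=\frac{XW_--YW_+}{2u^2},\label{Nt}\\
&\partial_xW_+=n(1+\nu)W_+-nP_+\mathcal N,\label{Wp}\\
&\partial_xW_-=-n(1-\nu)W_-+nP_-\mathcal N,\label{Wm}\\
&\partial_x\big(e^xW_-/X\big)=e^xfu\,\mathcal N/X^2\quad\text{where }X\ne0 .\label{Wm2}
\end{align}
The \emph{crest} is the largest zero $s_*$ of $u_x$, and $H$ is the value of $u$ there. At a nondegenerate crest $X=Y=H$ and $H_t=\frac12(P_--P_+)$, so
\begin{equation}\label{Ht}
\partial_yH^2=\omega-\hat W_+(s_*),\qquad\omega:=\hat W_-(s_*).
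\end{equation}

From here on $C$ denotes absolute constants. We fix a small $\delta>0$, then a large $K$, and then a large $p_0$. We put
\[
\ell=p^{-1/2},\qquad L_0=\frac{\log2}{K+2}.
\]
Suppose $|s|\le1$, $\frac12\le u(s)\le2$, and $u>0$, $|\nu|\le2$ on $[s,\infty)$. Then $\mathbf e\ge u(s)^{p+1}/(2(p+1)^2)$, and hence
\begin{equation}\label{ub}
\log u(s)\le b+\ell .
\end{equation}

\subsection{Formation of a regular crest}

\begin{lemma}\label{lem:reg}
Suppose $\tilde b(y_1)\ge-\ell$ and $b(y_1)\le2\ell$. Then at time $y_1$
\[
u\ge\tfrac34e^{-|s|}\quad\text{and}\quad|\mathcal N|\le\tfrac\delta2e^{-Ks}\qquad\text{for }s\ge-L_0,
\]
and there is a crest with $|s_*|+|\log H|\le C\ell$.
\end{lemma}

\begin{proof}
\emph{Far ahead.} Let $L\in\{0,L_0\}$ and consider the region
\[
y\le y_1,\qquad x\ge y_1-L,\qquad s\ge2L+4\ell .
\]
With each of its points it contains all earlier points and all points further right. In it $y_1-y\le s+L$, so $s+b\ge s-\ell-\frac12(s+L)\ge s/4$. By \eqref{hat}, $\hat f\le e^{-ps/4}$. Hence $\Gamma$ and $R_+\Gamma$ are at most $\frac4pe^{-ps/4}$.

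By \eqref{env} and $X=\Gamma-R_+\Gamma$, we get $|u-e^{-s}|\le e^{-ps/4}$ and $|1+\nu|\le e^{-\sqrt p/2}$. Then $|m|=|\Gamma_x|\le2p\Gamma$, and so $|\mathcal N|\le e^{-ps/4}$.

\emph{Near the front.} Now let $y\le y_1$, $x\ge y_1-L_0$ and $s\le3L_0$. A given $x$ spends time at most $4L_0$ in this zone. By \eqref{hat} and the previous step,
\[
\int_x^\infty e^{x'-x}\Gamma\,dx'=\int_{-\infty}^y\int_x^\infty e^{x'-x}\hat f\,dx'\,dy'\le CL_0 .
\]
Hence $u=1+O(L_0)$ and $R_+\Gamma\le CL_0$. Since $X\ge-R_+\Gamma$, we have $\nu\ge-2$.

Suppose that $|\mathcal N|\le\delta$ in the zone up to some time. By \eqref{ric}, $\nu_x>0$ wherever $\nu=2$. Moving left from $s=3L_0$, we conclude that $\nu\le2$. So $\Gamma=X+R_+\Gamma\le C$. The first form of \eqref{Nt} and \eqref{hat} give $|\partial_y\mathcal N|\le C(1+\hat f/p)$. Since $\int\hat f\,dy=\Gamma$,
\[
|\mathcal N|\le e^{-\sqrt p}+CL_0+C/p\le\delta/16 .
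\]
By continuity this holds up to $y_1$. As $e^{-3KL_0}\ge\frac18$, the bounds for $u$ and $\mathcal N$ follow.

\emph{The crest.} At time $y_1$, \eqref{ub} gives $\log u\le3\ell$ for $|s|\le L_0$. The first step with $L=0$ gives $\nu<0$ for $s\ge4\ell$, and $\log u(4\ell)\ge-5\ell$. Let $s_*$ be the largest zero of $\nu$ in $[-L_0,4\ell]$, or $-L_0$ if there is none. Write \eqref{ric} as
\begin{equation}\label{ric2}
(1+\nu)_x=-(n-1)(1-\nu)(1+\nu)+n\,\mathcal N/u .
\end{equation}
On $[s_*,4\ell]$ we have $1-\nu\ge1$, so $1+\nu\le e^{-(n-1)(s-s_*)}+C\delta$. Integrating,
\[
8\ell\ge\log u(s_*)-\log u(4\ell)\ge\tfrac12(4\ell-s_*)-C/p .
\]
Thus $s_*\ge-13\ell>-L_0$, so $s_*$ is a zero of $\nu$. Also $-5\ell\le\log H\le3\ell$.
\end{proof}

\subsection{Repulsion}

Under the hypotheses of Lemma \ref{lem:reg}, define a majorant $D(y)$ and a depth $L(y)$ by
\begin{equation}\label{D}
D'=-\frac K2D+C_0|\omega|,\qquad D(y_1)=\frac\delta2,\qquad De^{(K+2)L}=\delta .
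\end{equation}
Here $C_0$ is the absolute constant in \eqref{Ny} below. Note that $L(y_1)=L_0$. Also $L'<1$, so $y-L(y)$ is increasing.

\begin{lemma}\label{lem:rep}
Under the hypotheses of Lemma \ref{lem:reg}, the crest persists up to the first time $y_2\le\infty$ at which $\log H=\frac1{10K}$. On $[y_1,y_2]$ we have:
\begin{enumerate}
\item[(a)] $|s_*|\le\frac1{8K}$, and for $s\ge-L$, $\ |\mathcal N|\le De^{-Ks}$, $\ u\ge\frac12e^{-|s|}$ and $|\nu|\le2$;
\item[(b)] $|\partial_yH^2|\le|\omega|+CD$, and for $y'\le y''$
\[
H^2(y'')-H^2(y')\ge\frac12\int_{y'}^{y''}|\omega|\,dy-\frac CKD(y');
\]
\item[(c)] $-\frac1{40K}\le\log H(y)\le\tilde b(y+1)+2\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a continuity argument, with the assumptions
\begin{equation}\label{boot}
D\le\tfrac34\delta,\qquad|s_*|\le\tfrac1{8K},\qquad|\mathcal N|\le2De^{-Ks}\ \text{ and }\ u\ge\tfrac12e^{-|s|}\ \text{ for }s\ge-L .
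\end{equation}
They hold strictly at $y_1$. Nothing is lost at $s=+\infty$, where $e^su\to1$ and $\mathcal N=O(e^{-ps/2})$. The first two assumptions imply $L\ge\frac1{4K}\ge2|s_*|$.

\emph{Step 1: the shape of $u$.} By \eqref{boot}, $|\mathcal N|/u\le CDe^{-(K-1)s}$ for $s\ge s_*$, and $|\mathcal N|/u\le C\delta e^{-L}$ for $-L\le s\le s_*$. By \eqref{ric}, $\nu_x<0$ at every zero of $\nu$. So the crest is nondegenerate, $\nu<0$ to its right, and $\nu>0$ on $[-L,s_*)$. Integrate \eqref{ric2} to the right of $s_*$, and the analogous equation for $1-\nu$ to the left:
\begin{align*}
-CDe^{-(K-1)s}\le1+\nu&\le e^{-(n-1)(s-s_*)}+CDe^{-(K-1)s},&&s\ge s_*,\\
|1-\nu|&\le e^{-(n-1)(s_*-s)}+C\delta e^{-L},&&-L\le s\le s_* .
\end{align*}
Integrating once more and using $e^su\to1$, we find
\begin{equation}\label{shape}
|s_*+\log H|\le C\delta/K,\qquad\tfrac34e^{-|s|}\le u\le2e^{-|s|}\quad\text{for }s\ge-L .
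\end{equation}
We also find $|\nu|\le2$ and $u\le H\exp\big(\frac1{n-1}-\frac34|s-s_*|\big)$.

On $[s_*,s_*+1/p]$ we have $\hat f\ge e^{-2}\hat f(s_*)$, so \eqref{hat} gives $\hat f(s_*)\le Cp$. Therefore
\begin{equation}\label{fhat}
\hat f\le Cp\,e^{-\frac34p|s-s_*|}\quad\text{for }s\ge-L .
\end{equation}
It follows that $\hat P_+\le Ce^{-\frac34p(s-s_*)}$ for $s\ge s_*$, and $\hat P_+\le Ce^s$ for $-L\le s\le s_*$.

\emph{Step 2: the functions $W_\pm$.} Integrating \eqref{Wp} from $+\infty$,
\[
\hat W_+(s)=n\int_s^\infty\exp\Big(-n\int_s^{s'}(1+\nu)\Big)\hat P_+\mathcal N\,ds' .
\]
We have $1+\nu\ge-\frac12$ to the right of the crest and $1+\nu\ge1$ to its left. Hence
\[
|\hat W_+|\le CDe^{-|s|-Ks}\quad\text{for }s\ge-L .
\]
For $s\ge s_*$ we integrate \eqref{Wm} from the crest. Since $1-\nu\ge1$ and $\hat P_-\le2e^{-s}$,
\[
|\hat W_-|\le C(|\omega|+D)e^{-(K+1)s}.
\]
For $-L\le s\le s_*$ we have $X\ge u$. Then \eqref{Wm2} and \eqref{fhat} give
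\begin{equation}\label{behind}
\Big|\frac{e^s\hat W_-}X-\frac{e^{s_*}\omega}H\Big|\le CD\int_{-L}^{s_*}\hat f\,e^{-Ks'}ds'\le CD .
\end{equation}
Inserting these three bounds in \eqref{Nt}, we obtain
\begin{equation}\label{Ny}
|\partial_y\mathcal N|\le C_0(|\omega|+D)e^{-Ks}\quad\text{for }s\ge-L .
\end{equation}
Since $y-L$ is increasing, a point $x$ with $s\ge-L$ has satisfied this inequality since time $y_1$. Hence
\[
e^{Ks}|\mathcal N|\le\frac\delta2e^{-K(y-y_1)}+C_0\int_{y_1}^ye^{-K(y-y')}(|\omega|+D)\,dy'\le D(y),
\]
where we used \eqref{D} and $K\ge2C_0$.

\emph{Step 3: the sign of $\omega$.} Here we use $P_-\ge0$, which is all we know about the solution behind $s=-L$. At $s=-L$, \eqref{fhat} gives
\[
\frac{\hat W_-}X\ge-\frac{2\hat F}X\ge-\frac{\hat f}n\ge-Ce^{-3pL/8}.
\]
Since $L\ge\frac1{4K}$ and $p$ is large, $e^{-3pL/8}\le\delta e^{-(K+2)L}=D$. So \eqref{behind} gives $\omega\ge-CD$, and hence $\omega\ge|\omega|-CD$. By \eqref{Ht},
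\[
|\omega|-CD\le\partial_yH^2\le|\omega|+CD .
\]
By \eqref{D},
\[
\int_{y'}^{y''}D\,dy\le\frac2K\Big(D(y')+C_0\int_{y'}^{y''}|\omega|\,dy\Big).
\]
For large $K$ this proves (b).

\emph{Step 4: closing the argument.} By (b) with $y'=y_1$,
\[
\log H\ge-C\ell-C\delta/K\ge-\frac1{40K}.
\]
Since $\log H\le\frac1{10K}$, (b) also gives $\int_{y_1}^y|\omega|\le C/K$. Thus $D\le\frac\delta2+\frac CK\le\frac23\delta$. By \eqref{shape}, $|s_*|\le\frac1{9K}$. All the assumptions \eqref{boot} have been improved, so they hold up to $y_2$.

Finally, \eqref{ub} gives $b\ge\log H-\ell\ge-\frac18$ on $[y_1,y_2]$. So $\tilde b\ge-\frac18$ there, and \eqref{tb} gives the upper bound in (c).
\end{proof}

\subsection{Conclusion}

We make two remarks. First, by \eqref{tb}, the hypotheses of Lemma \ref{lem:reg} hold whenever $\tilde b(y_1)\ge-\ell$ and $\tilde b(y_1+1)\le\ell$.

Second, suppose that Lemma \ref{lem:rep}(a) holds with $D\to0$ and $H\to H_\pm>0$ as $y\to\pm\infty$. Then $L\to\infty$, and \eqref{ric} gives $\nu\to-\tanh((n-1)(s-s_*))$ locally uniformly. So $u$, centred at its crest, converges in $C^1_{\rm loc}$ to the soliton $Q_{c_\pm}$ of height $H_\pm$. The convergence holds in $H^1_a$, because $|u|+|u_x|\le3e^{-s}$ on the right and $u$ is bounded in $H^1$.

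\emph{The limit $y\to+\infty$.} Scale so that $\sup\tilde b=0$ and choose $y_1$ with $\tilde b(y_1)\ge-\ell$. By Lemma \ref{lem:rep}(c), $\log H\le2\ell$, so $y_2=\infty$. By (b), $\omega$ is integrable. Hence $D$ is integrable and tends to zero, and $H$ has a limit $H_+$. This gives the convergence to $Q_{c_+}$. By (c), in any normalization,
\begin{equation}\label{Hplus}
\log H_+\ge\sup\tilde b-\frac1{40K}.
\end{equation}

\emph{The limit $y\to-\infty$.} By Lemma \ref{lem:finite} we can rescale so that $\limsup_{y\to-\infty}\tilde b=0$. There are $y^*$ with $\tilde b\le\ell$ on $(-\infty,y^*+1]$, and $y_j\to-\infty$ with $\tilde b(y_j)\ge-\ell$. Apply Lemma \ref{lem:rep} starting from $y_j$. By (c), $\log H\le3\ell$ up to $y^*$. So the exit time, which we still call $y_2$, is larger than $y^*$ and does not depend on the starting time. By (b), $\omega$ is integrable on $(-\infty,y_2)$. Letting $j\to\infty$, we see that (a) and (b) hold on $(-\infty,y_2)$ with
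\[
D(y)=C_0\int_{-\infty}^ye^{-K(y-y')/2}|\omega(y')|\,dy' ,
\]
where $L=\infty$ if $D=0$. This function is integrable and tends to zero at $-\infty$. Hence $H$ has a positive limit $H_-\le e^{3\ell}$, and we get the convergence to $Q_{c_-}$.

\emph{Comparison.} If $y_2<\infty$, then (c) gives $\sup\tilde b\ge\frac1{10K}-2\ell$. By \eqref{Hplus},
\[
\log H_+\ge\frac3{40K}-2\ell>3\ell\ge\log H_- ,
\]
so $c_+>c_-$. If $y_2=\infty$, then (b) gives
\[
H_+^2-H_-^2\ge\frac12\int_\R|\omega|\,dy ,
\]
so $c_+\ge c_-$. In case of equality, $\omega\equiv0$ and $D\equiv0$. Then $u>0$ and $\mathcal N=0$ on the whole line. By \eqref{ric}, $u(t)$ is a translate of a soliton profile, and by uniqueness for the Cauchy problem $u$ is a soliton. \qed

\end{document}
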